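# Triple correlation densities of inhomogeneous quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that, for almost every $(\alpha,\beta)$, the numbers $(m-\alpha)^2+(n-\beta)^2$ have the three-point correlations of a Poisson process. The error term saves a power, and the exceptional shifts form a set of Hausdorff dimension less than two. The same holds for every positive definite binary form. For typical shifts, this carries Marklof's theorem on the Berry–Tabor conjecture from pairs to triples. The proof applies van der Corput's method to the circumcentres of lattice triangles.

## 1. Introduction

1.1. Let $L\subset\mathbb R^2$ be a lattice of covolume one, with dual $L^*$, and let $\xi\in\mathbb T=\mathbb R^2/L$. List the numbers
$$|m-\xi|^2,\qquad m\in L,$$
with multiplicity as $\lambda_1\le\lambda_2\le\cdots$. Their mean density is $\pi$. The $4\pi^2\lambda_j$ are the energy levels of the flat torus $\mathbb R^2/L^*$ with Aharonov–Bohm flux $\xi$. Berry and Tabor [2] predict that, for generic $\xi$, their local statistics are Poissonian.

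1.2. Marklof [11, Th. 1.8] confirmed this for the pair correlation. If $L=\mathbb Z^2$ and $\xi=(\alpha,\beta)$, with $\alpha$ diophantine and $1,\alpha,\beta$ rationally independent, then
$$\frac1{\pi\lambda}\#\{j\ne k:\ \lambda_j,\lambda_k\le\lambda,\ \lambda_j-\lambda_k\in[a,b]\}\longrightarrow\pi(b-a).$$

1.3. We treat the next order. For a bounded rectangle $\Omega=I_1\times I_2$, the *triple correlation function* is
$$R_3[\Omega](\lambda)=\frac1{\pi\lambda}\#\{(i,j,k)\text{ distinct}:\ \lambda_i,\lambda_j,\lambda_k\le\lambda,\ (\lambda_i-\lambda_k,\lambda_j-\lambda_k)\in\Omega\}.$$
For a Poisson process of density $\pi$, its limit is $\pi^2|\Omega|$.

**1.4. Theorem.** *There is an absolute constant $\delta>0$ such that, for every $L$, every $B\ge1$ and all $\lambda\ge1$,*
$$\int_{\mathbb T}\Big|R_3[\Omega](\lambda)-\pi^2|\Omega|\Big|\,d\xi\ll_{L,B}\lambda^{-\delta},$$
*uniformly for rectangles $\Omega\subset[-B,B]^2$.*

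**1.5. Theorem.** *There is an absolute constant $\delta'>0$ with the following property. For every $L$, and every $\xi$ outside a subset of $\mathbb T$ of Hausdorff dimension at most $2-\delta'$,*
$$R_3[\Omega](\lambda)=\pi^2|\Omega|+O_{L,\xi,\Omega}(\lambda^{-\delta'})$$
*for all bounded rectangles $\Omega$.*

The pair correlation bounds the frequency of small gaps only from above. The triple correlation gives a lower bound that matches it to first order. The predicted value below is $1-\mathrm e^{-s}$.

**1.6. Corollary.** *Let $L=\mathbb Z^2$. For almost every $\xi$ and all $s>0$, every limit point of $\frac1N\#\{j\le N:\pi(\lambda_{j+1}-\lambda_j)\le s\}$ lies in $[s-\frac12s^2,\ s]$.*

1.7. *Remark.* Some shifts must be excluded. For $L=\mathbb Z^2$ and rational $\xi$ the mean multiplicity is unbounded [11, A.10], so $R_3[\Omega]$ diverges when $0\in\Omega$. The ideal result would hold under an explicit diophantine condition, as in 1.2, and for all orders. We obtain neither: the exceptional set in Theorem 1.5 is not explicit, and the method stops at order three.

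1.8. *A brief review.* Marklof's theorem was extended to general flat two-tori with flux by Margulis and Mohammadi [10], and made effective by Strömbergsson and Vishe [13]. A second moment averaged over $\xi$ had been computed earlier by Cheng, Lebowitz and Major [3]. Without flux, the pair correlation was found by Sarnak [12] for almost all two-tori, by Eskin, Margulis and Mozes [4] for diophantine ones, and with a rate by Lindenstrauss, Mohammadi and Wang [9]. Kim, Marklof and Welsh [8] treat rectangular three-tori.

Less is known about higher orders. VanderKam [15] obtains $k$-point correlations for almost all tori of dimension at least $2k$. The closest work in dimension two is by Aistleitner, Blomer and Radziwiłł [1]. They evaluate the *mean* of the triple correlation over the moduli of the torus, without flux, and leave almost sure convergence open. We know of no published almost sure limit theorem of order three for flat two-tori, with or without flux.

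Fourier expansion in the centre of the circle goes back to Kendall [7]. The saving in Section 6 is modelled on van der Corput's improvement of the exponent $\frac13$ in the circle problem.

## 2. The plan

2.1. Three values of size $R^2$ typically differ by $O(1)$ when $\xi$ lies within about $1/R$ of the circumcentre of the three lattice points. Up to translation there are about $R^4$ lattice triangles $K$ of size $R$. We must show that their circumcentres $c(K)$, taken modulo $L$, are evenly shared among most discs of radius $1/R$. By Parseval's identity, this amounts to a bound of the shape
$$\sum_{h\in L^*,\ 0<|h|\le R}\Big|\sum_K e(h\cdot c(K))\Big|^2=o(R^8),\qquad e(x)=\mathrm e^{2\pi ix}.$$

2.2. We sort the triangles into $R^2$ cells, by fixing the directions of the three radii to within $R^{-2/3}$. On average, each cell puts one centre in each disc. Section 5 shows that the centres from one cell do not cluster. With Cauchy's inequality this gives $R^{8+\varepsilon}$, which just fails.

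It is therefore enough to decorrelate a few nearby cells. Take two nearly concentric triangles from such cells, and fix the differences of corresponding vertices. Then $K$ lies near a surface in $\mathbb R^4$, where we expect $R^{2/3}$ lattice points. Poisson summation turns the error into $R^{2/3}$ oscillating terms of size one, so any cancellation among them will do. Section 6 finds it, and Section 7 completes the proofs.

2.3. *Notation.* Throughout, $R$ is large and
$$\Delta=R^{1/3},\qquad E=R^\eta,$$
where $\eta>0$ is a small absolute constant chosen last. Constants in $\ll$ may depend on $L,B,\eta$.

We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $X\ll E^CY$ with $C$ independent of $L,B,\eta$. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. A function is *tame* if its derivatives of each fixed order, including zero, are $\lesssim1$. Only boundedly many orders and exponents $C$ will occur, so we may assume that $E^C\le R^{10^{-5}}$ for all of them. *Negligible* means $O(R^{-100})$.

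We use nonstationary and stationary phase [6, Ths. 7.7.1, 7.7.5] with tame data and Hessian determinant $\gtrsim1$ in modulus. Partitioning into balls of radius $E^{-C}$ and rescaling shows that the constants in these theorems are then $\lesssim1$.

## 3. Lattice triangles

3.1. For three points $z_i\in\mathbb R^2$, let $[z_i]$ be the matrix with rows $z_1-z_3$ and $z_2-z_3$. A *triangle* is a matrix $K=[k_i]$ with $k_3=0$. Lattice triangles are the elements of $L^2\subset\mathbb R^4$.

If $\det K\ne0$, let $c(K)$ be the circumcentre and $r$ the circumradius. Define $\theta=(\theta_1,\theta_2,\theta_3)$ by
$$p_i:=k_i-c(K)=r\omega_i,\qquad \omega_i=(\cos\theta_i,\sin\theta_i).$$
Then $K=rK_\theta$, where $K_\theta=[\omega_i]$ and $|\det K_\theta|=4\prod_{i<j}|\sin\frac12(\theta_i-\theta_j)|$.

We call $K$ *regular* if $R/2\le r\le3R$ and $|\det K|\ge R^2/E$. Near regular triangles, $c/R$, $r/R$ and $\theta$ are tame functions of $K/R$. A *weight* is a tame function $a$ such that $a(K/R)$ is supported on regular triangles.

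3.2. Fix $\theta$ with $\det K_\theta\ne0$. The *linear coordinates* $(X,Y)\in\mathbb R\times\mathbb R^3$ at $\theta$ are defined by
$$K=[X\omega_i+Y_i\omega_i^\perp].$$
This map has determinant $\pm\det K_\theta$. To see this, add a common translation to the three points and resolve the $i$th point in the frame $\omega_i,\omega_i^\perp$. We obtain the Blaschke–Petkantschin formula
$$dK=|\det K|\,r\,dr\,d\theta.\tag{1}$$
The $i$th point has squared length $X^2+Y_i^2$. Hence
$$c(K)=-X\omega_3-Y_3\omega_3^\perp+\tfrac12K^{-1}q(Y),\qquad q(Y)=\binom{Y_1^2-Y_3^2}{Y_2^2-Y_3^2}.\tag{2}$$

**3.3. Lemma.** *Let $\mathcal A(K)$ be the area of the set of $p$ with $|p|\le2R$ and $\big||k_i|^2-2k_i\cdot p\big|\le B$ for $i=1,2$. The sum of $\mathcal A(K)$ over lattice triangles with distinct vertices and $|\det K|\le2R^2/E$ is $O(R^2E^{-1/3}\log R)$.*

*Proof.* Relabelling the vertices changes only the constants, so assume $|k_1|\le|k_2|\le|k_1-k_2|\ll R$. Multiplying the two conditions by the adjugate of $K$ gives
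$$|k_1||k_2||k_1-k_2|\ll R|\det K|+|k_2|.$$
Apart from $O(1)$ triangles, each with $\mathcal A(K)\ll R$, it follows that $|k_1|^3\ll R|\det K|$. Thus $\det K\neq0$, $|k_1|\ll RE^{-1/3}$ and $\mathcal A(K)\ll1/|\det K|$.

If $k_1$ is $g$ times a primitive vector, then $\det K\in g\mathbb Z$, and each value comes from $O(gR/|k_1|)$ vectors $k_2$. So the sum over $k_2$ is $O(R|k_1|^{-1}\log R)$. Now sum over $k_1$. ∎

**3.4. Lemma.** *For a weight $a$, put*
$$S(h)=\sum_{K\in L^2}a(K/R)\,e(h\cdot c(K)).$$
*Then $S(h)\lesssim R^3|h|$ for all nonzero $h\in L^*$.*

*Proof.* Fix $k_1$. In a suitable orthonormal frame, $k_1=R(\kappa,0)$ and $k_2=R(x,y)$, with $\kappa\approx|y|\approx1$. Then
$$c(K)=\tfrac R2(\kappa,f(x,y)),\qquad f=y+(x^2-\kappa x)/y.$$
The Hessian determinant of $f$ is $-\kappa^2/y^4$. Up to a constant the phase is $nf$, where $\operatorname{dist}(k_1,\mathbb Rh)\ll|n|\ll R|h|$.

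Apply Poisson summation in $k_2$. All but $\lesssim(1+|n|/R)^2$ frequencies have negligible total, and each remaining one contributes $\lesssim R^2/(1+|n|)$. The sum over $k_2$ is thus $\lesssim R^2/(1+|n|)+|n|$. Summing over $k_1$ gives the claim. ∎

3.5. *Cells.* Let $Q=\lceil R^{2/3}\rceil$. For $P\in(\mathbb Z/Q\mathbb Z)^3$ put $\theta_P=2\pi P/Q$. The *cell* $P$ consists of the regular triangles with $|\theta-\theta_P|_\infty\le2\pi/Q$. Fix a smooth partition of unity $\chi_P(\theta)$ subordinate to these cubes, with derivatives of order $n$ bounded by $O(Q^n)$.

A nonempty cell is *good* if, for all $W\in[\Delta,R]$ and all nonzero $v\in L^2$,
$$\frac{|v|}R+\frac{\operatorname{dist}(v,\mathbb RK_{\theta_P})}W\ge E^{-2}(RW^3)^{-1/4}.$$
Otherwise it is *bad*. We use the following immediate consequence. Let $P$ be good, $\Delta\ll W\le R$ and $|K_*-K_{\theta_P}|\lesssim W/R$. Then
$$0\neq XK_*+v'\in L^2\quad\Longrightarrow\quad\frac{|X|}R+\frac{|v'|}W\gtrsim(RW^3)^{-1/4}.\tag{3}$$

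**3.6. Lemma.** *The bad cells contain $O(R^4E^{-5}\log R)$ lattice triangles.*

*Proof.* At the cost of constants we may restrict $W$ to powers of two. Put $V=(R/W)^{3/4}$. A vector $v$ violating the condition has $|v|\ll E^{-2}V$. Its line makes an angle $O(\varphi_v)$ with $K_{\theta_P}$, where
$$\varphi_v=E^{-2}V^{-1/3}/|v|\gg R^{-2/3}.$$
Every triangle in the cell then makes an angle $O(E\varphi_v)$ with this line. There are $O(R^4E^3\varphi_v^3)$ such lattice triangles, and $\sum_v\varphi_v^3\ll E^{-8}$. ∎

## 4. Two counting lemmas

4.1. We use the classical estimate (see [5])
$$\#\{d\in L+\zeta:|d|^2\le x\}=\pi x+O(1+x^{1/3}),\tag{4}$$
which is uniform in $\zeta\in\mathbb R^2$. For a triple of vectors $d=(d_1,d_2,d_3)$ we always write $n_i=|d_i|^2$.

**4.2. Lemma.** *Let $1\le G_1\le G_2\le\rho^2$. Uniformly in $\zeta$, the number of $d\in(L+\zeta)^3$ with $|d_i|\asymp\rho$, $|n_1-n_2|\le G_1$ and $|n_1-n_3|\le G_2$ is*
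$$\ll_\varepsilon\rho^{2+\varepsilon}(G_1G_2+\rho^{2/3}).$$

*Proof.* We first show that, for $U,G\ge1$,
$$\#\{\nu,\nu'\in L^*:\ |\nu|,|\nu'|\le U,\ \big||\nu|^2-|\nu'|^2\big|\le G\}\ll GU^{2+\varepsilon}.\tag{5}$$
Put $k=\nu-\nu'$ and $l=\nu+\nu'$, so that $|k\cdot l|\le G$. We may assume that both are nonzero. Let their dyadic sizes be $A_1,A_2$, and those of their primitive parts $a_1,a_2$.

The angle between $k$ and $l$ is within $O(G/A_1A_2)$ of a right angle. Primitive vectors of size $a$ have directions $\gg a^{-2}$ apart. So the number of primitive pairs is
$$\ll\min(a_1,a_2)^2\big(1+\max(a_1,a_2)^2G/A_1A_2\big)\ll Ga_1a_2.$$
Each gives $O(A_1A_2/a_1a_2)$ pairs $k,l$, and (5) follows.

Next let $N_G(x)$ count the points of $L+\zeta$ whose squared length is within $2G$ of $x$. We claim that, for $x\asymp\rho^2$,
$$N_G\ll G+|e_G|,\qquad e_G\ll\rho^{2/3},\qquad\int_{x\asymp\rho^2}|e_G|^2dx\ll\rho^{2+\varepsilon}G.\tag{6}$$
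For $G\ge\rho^{2/3}$, (4) allows $e_G=0$. Otherwise majorize $N_G$ using a smooth compactly supported function $w$. Poisson summation gives the main term $\pi G\int w$ and the error
$$e_G(x)=\pi G\sum_{0\ne\nu\in L^*}e(\nu\cdot\zeta)\int w(v)J_0\big(2\pi|\nu|\sqrt{x+Gv}\big)\,dv.$$
The pointwise bound follows from (4).

Integration by parts removes the terms with $|\nu|>\rho^{1+\varepsilon}/G$. For the rest, fix $v$ and a dyadic range $|\nu|\asymp U$, and insert $J_0(y)=(2/\pi y)^{1/2}\cos(y-\pi/4)+O(y^{-3/2})$. By (5), the mean square in $x$ of this part of the $\nu$-sum is
$$\ll(\rho U)^{-1}\#\{|\nu|,|\nu'|\asymp U:\big||\nu|-|\nu'|\big|\le1/\rho\}+U\rho^{-3}\ll\rho^{O(\varepsilon)}/G.$$
Minkowski's inequality now gives (6).

Finally, the number of triples is at most $G_1^{-1}\int_{x\asymp\rho^2}N_{G_1}^2N_{G_2}\,dx$. Insert (6), and bound $\int|e_{G_1}|^2|e_{G_2}|$ by taking the supremum of the last factor. ∎

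**4.3. Lemma.** *Let $M\ge2$, $0<t\le2$ and $\beta\in\mathbb R^3$. Let $b$ and $\gamma$ be the largest and smallest of the $|\beta_i-\beta_j|$, $i\neq j$, and suppose $b\le1$. Let $\Lambda\subset\mathbb R^4$ be a lattice with no nonzero vector shorter than $M^{-3}$. Let $\mathcal M$ count the points $(s,y_1,y_2,y_3)$ of a translate of $\Lambda$ such that*
$$s>0,\qquad\tfrac15\le s^2-t^2\le10,\qquad|y_i|\le1,$$
*and the three numbers $y_i^2-\beta_i(s^2-t^2)$ differ by at most $M^{-4}$.*

(i) *We have $\mathcal M\ll M^6$.*

(ii) *If $\gamma\ge M^{-2}$ and $M^2tb\ge1$, then*
$$\mathcal M\ll\frac{M^4(\log M)^2}{tb\gamma}\Big(t^{1/2}+(M^2tb)^{-1/2}\Big).$$

4.4. *Proof.*

4.4.1. We may assume $0=\beta_1\le\beta_2\le\beta_3=b$ and $y_2,y_3\ge0$. In this proof $j\in\{2,3\}$. Put $g=\sqrt{s^2-t^2}$ and $\kappa=g'(s)$, so that $g,\kappa\asymp1$ and $|\kappa'|\asymp t^2$.

Each $y_j$ lies within $\min(M^{-4}/|y_1|,M^{-2})$ of $(y_1^2+\beta_jg^2)^{1/2}$, which is a uniformly Lipschitz function of $(s,y_1)$. Dividing the $(s,y_1)$-plane into squares of side $M^{-3}$ gives
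$$\mathcal M\ll M^3\sum_{1\le n\ll M^3}\big(1+\min(M^2/n,M)\big)^2\ll M^6.$$
This proves (i).

4.4.2. For (ii), write $u=y_1/g\in[-3,3]$ and $z_j(u)=\sqrt{u^2+\beta_j}\ge1/M$. Then $y_j=gz_j+O(M^{-4}/z_j)$.

Consider the counted points in a small rectangle
$$|s-s_*|\le(M^2t)^{-1},\qquad|u-u_*|\le M^{-2}.$$
On it, $g$ is affine up to $O(M^{-4})$. Since $z_j''\le1/z_j$, we also have $z_j(u_*)z_j(u)=\beta_j+u_*u+O(M^{-4})$. Therefore
$$z_j(u_*)y_j=\beta_jg(s)+u_*y_1+O(M^{-4}).$$
So the difference $v=(v_0,\dots,v_3)\in\Lambda$ of two such points satisfies, at $(s,u)=(s_*,u_*)$,
$$v_0\ll(M^2t)^{-1},\qquad\sigma:=v_1-u\kappa v_0\ll M^{-2},\qquad z_jv_j=uv_1+\beta_j\kappa v_0+O(M^{-4}).\tag{7}$$
Let $\mathcal E_v$ be the set of $(s,u)$ in our range where (7) holds. Averaging over $(s_*,u_*)$ gives
$$\mathcal M\ll tM^4\sum_{v\in\Lambda}|\mathcal E_v|.\tag{8}$$

4.4.3. Divide the $s$-range into $\asymp1+Mtb^{1/2}$ equal intervals $I$. On each, $\kappa$ varies by $O(t/Mb^{1/2})$.

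Put $\ell=t^{1/2}/(Mb^{1/2})\le t$. Divide the $u$-range into intervals $J$ of length $\asymp\ell z_2^2$, on each of which $z_2$ varies by a bounded factor. Then $\sum_Jz_2^2\ll1/\ell$.

Suppose that $\mathcal E_v$ meets $I\times J$. On this rectangle $\sigma$ varies by $O(\sigma_0)$, where
$$\sigma_0=M^{-3}(tb)^{-1/2}\le M^{-2}.$$
The function $T_j=(uv_1+\beta_j\kappa v_0)/z_j$ satisfies
$$\partial_uT_j=\frac{\beta_j\sigma}{z_j^3}\ll\frac{b^{1/2}}{M^2z_2^2},\qquad\partial_\kappa T_j=\frac{\beta_jv_0}{z_j}\ll\frac{b^{1/2}}{M^2t}.$$
So it varies by $O(M^{-3})$ on $I\times J$. By (7), $v_j=T_j+O(M^{-3})$ at the centre of $I\times J$. Evaluate $\sigma$ at this centre too. Then each square of side $M^{-3}$ in the $(v_0,\sigma)$-plane accounts for only $O(1)$ such vectors $v$.

4.4.4. We claim that
$$|\mathcal E_v\cap(I\times J)|\ll\min\Big(|I|,\frac{M^{-4}}{bt^2|v_0|}\Big)\times\begin{cases}|J|,&|\sigma|\le C\sigma_0,\\[1mm]\dfrac{M^{-4}z_2^2}{b\gamma|\sigma|},&|\sigma|>C\sigma_0,\end{cases}\tag{9}$$
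for a large constant $C$. For fixed $u$, the last condition in (7) with $j=3$ gives the first factor. It remains to bound the projection to the $u$-axis when $|\sigma|>C\sigma_0$.

Eliminating $\kappa$ from (7) gives
$$G(u):=b(z_2v_2-uv_1)-\beta_2(z_3v_3-uv_1)\ll bM^{-4}.$$
At points of $\mathcal E_v$ we have $uv_j/z_j-v_1=-\beta_j\sigma/z_j^2+O(M^{-4}/z_j)$. Hence
$$G'(u)=-\frac{\sigma b\beta_2(b-\beta_2)}{z_2^2z_3^2}+O\Big(\frac{bM^{-4}}{z_2}\Big).$$
Note that $\beta_2(b-\beta_2)\asymp b\gamma$. If the main term does not dominate, then $M^{-4}z_2^2/(b\gamma|\sigma|)\gg z_2\gg|J|$ and (9) is trivial.

Otherwise the projection lies in the set where $|G|\ll bM^{-4}$ and $|G'|\gg|\sigma|b^2\gamma/z_2^2$. Since $G$ is algebraic of bounded degree, this set is a union of $O(1)$ intervals. This gives (9).

4.4.5. Sum (9) over the squares of 4.4.3, and then over $I$ and $J$. The sum factors. Apart from one logarithm each, the two factors are bounded by
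$$1+\frac{1+Mtb^{1/2}}{Mbt^2}\ll\frac1{tb^{1/2}}\Big(1+\frac1{Mtb^{1/2}}\Big)
\qquad\text{and}\qquad
M^3\sigma_0+\frac1{Mb\gamma\ell}\ll\frac1{(tb)^{1/2}\gamma}.$$
Inserting their product in (8) proves (ii). ∎

## 5. Nearly concentric triangles

From now on, primed letters refer to a second triangle $K'$.

**5.1. Proposition.** *Fix $A\ge1$. Let $\zeta\in\mathbb R^2$ and $0<t_0\le20$. The number of pairs of lattice triangles in good cells such that*
$$0<|K-K'|\le t_0R,\qquad|\theta-\theta'|\le E^AR^{-2/3},\qquad\operatorname{dist}\big(c(K)-c(K'),L+\zeta\big)\le1/R$$
*is $\lesssim R^4(t_0^{1/2}+R^{-1/2400})$. The exponent in $\lesssim$ depends only on $A$.*

5.2. *Proof.*

5.2.1. Choose $w\in L+\zeta$ within $1/R$ of $c(K)-c(K')$, and put
$$d_i=k_i-k_i'-w\in L-\zeta,\qquad\rho=r-r'.$$
The pair is determined by $K$ and $d$, and the $d_i$ are not all equal. Since $d_i=p_i-p_i'+O(1/R)$, we have
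$$|p_i-d_i|^2=r'^2+O(1),\qquad d_i=\rho\omega_i+\tilde O(\Delta),\qquad n_i=\rho^2+\tilde O(\Delta^2).\tag{10}$$
The last relation uses $|p_i-p_i'|^2=\rho^2+4rr'\sin^2\frac12(\theta_i-\theta_i')$. Put $D=R^{0.34}$.

5.2.2. *Short differences.* Suppose that all $|d_i|\le D$. Around each lattice triangle in a good cell, take the box in $(r,\theta)$-space of radius $E^{-C}R^{1/2}$ in $r$ and $E^{-C}R^{-7/6}$ in $\theta$. By (3) with $W=\Delta$, these boxes are disjoint if $C$ is large. Each has volume $\gtrsim R^{-3}$.

By (10), the three numbers $\omega_i\cdot d_i-n_i/2r$ agree up to $O(1/R)$ at $K$. Throughout its box they agree up to $O(\epsilon)$, where $\epsilon=D^2R^{-3/2}=R^{-0.82}$.

For fixed $r$ and a vector $k$, let $f_k(x)$ be the measure of the set of unit vectors $\omega$ with $|\omega\cdot k-|k|^2/2r-x|\le C\epsilon$. The number of pairs is then
$$\lesssim R^4\sup_{r\asymp R}\ \epsilon^{-1}\int\sum_df_{d_1}f_{d_2}f_{d_3}\,dx.\tag{11}$$
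We have $f_k\ll1$ and $\int f_k\ll\epsilon$. For $1\ll|k|\le D$ we also have
$$f_k(x)\ll\epsilon|k|^{-1/2}\sum_\pm\big(\big||k|-x_\pm\big|+\epsilon\big)^{-1/2}.$$
Here we may assume $|x|\le 2D$, and $x_\pm$ is the root of $y=\pm(x+y^2/2r)$ near $\pm x$.

Let $F$ be the sum of the $f_k$ over $k\in L-\zeta$ with $|k|\le D$, omitting one shortest vector $k_0$. By (4), the number of $k$ with $|k|\asymp U$ and $\big||k|-x_\pm\big|\le y\le U$ is $O(Uy+U^{2/3})$. Dyadic summation gives
$$\sup F\lesssim\epsilon D+\epsilon^{1/2}D^{1/6}\ll R^{-0.35},\qquad\int F\ll\epsilon D^2.$$
Hence $\epsilon^{-1}\int F^3\lesssim R^{-0.02}$. Since the $d_i$ are not all equal, the triples containing $k_0$ add only $\epsilon^{-1}\int 3f_{k_0}(f_{k_0}+F)F\lesssim R^{-0.35}$. So (11) is $\lesssim R^{3.98}$.

5.2.3. *Long differences.* Now suppose $\max|d_i|>D$. By symmetry we may assume $\rho>0$, and then $|d_i|=\rho(1+\tilde O(\Delta^2/\rho^2))$. Fix $d$, and put
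$$t=|d_3|/2R,\qquad W=\Delta/t.$$
We have $R^{-0.66}\ll t\le2$, and $t\lesssim t_0$ because $|r-r'|\lesssim|K-K'|$.

Define affine coordinates $(\tau,y)$ of $K$ by
$$K-\tfrac12[d_i]=\big[\tau d_i/n_i+y_id_i^\perp/|d_i|\big].$$
By (10), the linear map on the right, in the variables $(\tau/|d_3|,y)$, is within $\tilde O(W/R)$ of the map in 3.2. Since $W/R\ll R^{-1/150}$, its inverse has norm $\lesssim1$.

The points $z_i=p_i-\frac12d_i$ satisfy $[z_i]=K-\frac12[d_i]$ and
$$2z_i\cdot d_i=r^2-r'^2+O(1),\qquad|z_i|^2+\tfrac14n_i=\tfrac12(r^2+r'^2)+O(1).$$
The first relation shows that $\tau=\frac12(r^2-r'^2)+\tilde O(1)$, and that $y_i$ is the component of $z_i$ normal to $d_i$, up to $\tilde O(1/\rho)$. In particular $y_i\lesssim W$. The second relation then shows that the numbers $y_i^2+\tau^2/n_i+n_i/4$ agree up to $\tilde O(1/t)$. Now
$$n_i=2n_3-\frac{n_3^2}{n_i}+\frac{(n_i-n_3)^2}{n_i},$$
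and the last term is $\lesssim\Delta^4/\rho^2\ll1/t$. With $s=\tau/(R|d_3|)$, we conclude that the numbers
$$y_i^2+R^2\frac{n_3}{n_i}(s^2-t^2)$$
agree up to $\tilde O(1/t)$. Moreover $s^2-t^2=rr'/R^2+o(1)$.

Divide $y$ by $E^CW$, with $C$ large. This brings us to the setting of Lemma 4.3, with
$$|\beta_i-\beta_j|\asymp E^{-2C}|n_i-n_j|/\Delta^2,\qquad b\le1,$$
and with tolerance $\lesssim tR^{-2/3}$. Choose $M\approx R^{1/6}t^{-1/4}$ so that the tolerance is at most $M^{-4}$. By (3), nonzero lattice vectors have length $\gtrsim(RW^3)^{-1/4}\approx M^{-3}$ in these coordinates. After splitting the lattice into $\lesssim1$ cosets of an integer dilate, we may apply the lemma.

5.2.4. It remains to sum over $d$ with $t$ in a dyadic range. Put
$$Z=M^2t\gtrsim R^{1/300},\qquad\mu_0=\max(M^{-2},Z^{-3/2}).$$
Note that $\mu_0\Delta^4\gtrsim Rt^{1/2}\gg R^{2/3}$. Apply Lemma 4.2 with dyadic $G_2\lesssim\Delta^2$, after reordering the $d_i$. For every $\mu\ge\mu_0$ it gives
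$$\#\{d:b\gamma\le\mu\}\lesssim(tR)^2\Delta^4\mu\approx tR^4M^{-4}\mu.$$

By Lemma 4.3(i), the $d$ with $b\gamma\le\mu_0$ contribute
$$\lesssim tR^4M^2\mu_0=R^4\max(t,Z^{-1/2}).$$
If $b\gamma>\mu_0$, then $\gamma\ge M^{-2}$ and $M^2tb\ge Z^{1/4}$. By Lemma 4.3(ii), each dyadic range of $b\gamma$ contributes $\lesssim R^4(t^{1/2}+Z^{-1/8})$. Summing over the ranges proves the proposition. ∎

5.3. We shall use this in Fourier form. Let $\phi$ be tame and supported in $|h|\le3$, and let $1\le H\lesssim R$. Poisson summation gives
$$\sum_{h\in L^*}\phi(h/H)e(h\cdot x)\lesssim H^2\sum_{w\in L}(1+H|x-w|)^{-3}.$$
Put $x=c(K)-c(K')$, and sum the right side over the pairs in good cells that satisfy the first two conditions of 5.1. Sort the values $x-w$ into squares of side $1/R$, and apply the proposition to each square. The total is
$$\lesssim R^6(t_0^{1/2}+R^{-1/2400}).\tag{12}$$

## 6. Cancellation between cells

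6.1. Fix a weight $a$. For a good cell put
$$S_P(h)=\sum_{K\in L^2}a(K/R)\chi_P(\theta)\,e(h\cdot c(K)).$$
Regarding $h$ as a row vector, let
$$(u_1,u_2)=\tfrac12hK_{\theta_P}^{-1},\qquad u_3=-u_1-u_2.$$
Take a smooth partition of unity $\phi_1+\phi_2=1$ on $\mathbb R^2\setminus\{0\}$, homogeneous of degree zero, such that $|u_i|\ge\frac12|(u_1,u_2)|$ on the support of $\phi_i$. Define
$$U_P(h)=\phi_1(u_1,u_2)S_P(h),\qquad P_0=m(2,1,1),$$
where $m$ is a large absolute integer constant. Put $U_P=0$ if $P$ is not good. Everything below holds equally for $\phi_2$, with $P_0=m(1,2,1)$.

Let $\psi\ge0$ be smooth, supported in $\frac12\le|h|\le3$, and equal to $1$ on $1\le|h|\le2$. For $R^{2/5}\le H\le RE^2$ put
$$\mathcal C_j=\sum_P\sum_{h\in L^*}\psi(h/H)\,U_P(h)\,\overline{U_{P+jP_0}(h)}.$$

**6.2. Proposition.** *Fix $A\ge1$, and let $1\le|j|\le E^A$ and $t_0\ge E^{-A}$. The pairs with $|K-K'|>t_0R$ contribute $\lesssim R^{6-1/180}$ to $\mathcal C_j$. The exponent in $\lesssim$ may depend on $A$.*

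6.3. *Proof.*

6.3.1. Apply Poisson summation in $h$, with dual variable $w\in L$. Fix $P$, $K-K'$ and $w$. Use linear coordinates at $\theta_P$, scaled as
$$X=Rx_0,\qquad Y_i=\Delta x_i.$$
Then $L^2$ becomes a lattice $\Lambda$ of covolume $\approx R^{-2}$. By (3) and Minkowski's second theorem, all its successive minima are $\approx R^{-1/2}$. Those of $\Lambda^*$ are therefore $\approx R^{1/2}$.

The coordinates $x'$ of $K'$ differ from $x$ by a constant. Put $T=H\Delta^2/R\ge R^{1/15}$. The sum to be estimated is
$$\Sigma=H^2\sum_{x\in\Lambda}\int a_1(x,h)\,e(Th\cdot F(x))\,dh,\qquad F=\frac R{\Delta^2}\big(c(K)-c(K')-w\big),$$
where $a_1$ collects the weights and cutoffs.

The amplitude $a_1$ is tame. Indeed $\theta-\theta_P$ is a tame function of $Y/X$, equal to $Y/X+\tilde O(|Y/X|^2)$. So $Q(\theta-\theta_P)$ is tame in $x$, and likewise for $K'$.

In (2), the linear part contributes only a constant to $F$. Thus
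$$h\cdot F(x)=h\cdot F_0+\sum_{i=1}^3u_i\Big(\frac{x_i^2}{x_0}-\frac{x_i'^2}{x_0'}\Big)+R^{-2/3}h\cdot F_1(x),\tag{13}$$
with $F_0$ constant and $F_1$ tame.

6.3.2. Integrating by parts in $h$, we may discard all $(P,K-K',w)$ for which $|F|>1$ throughout the support. For the others, $F$ is tame.

For these, the vectors $d_i=k_i-k_i'-w\in L$ satisfy the last two relations of (10) at some point of the support. Also $K-K'=\rho K_\theta+\tilde O(\Delta)$, so $|\rho|\gtrsim R$. By (4) there are $\lesssim R^2\Delta^4$ such $d$. Each determines $K-K'$ and $w$. It also determines $\theta$ to within $\tilde O(\Delta/R)$, once the sign of $\rho$ is given. So $\lesssim R^{10/3}$ triples $(P,K-K',w)$ remain, and it suffices to prove
$$\Sigma\lesssim R^{8/3-1/180}.\tag{14}$$

6.3.3. *The Hessian.* Put $\vartheta_i=x_i/x_0-x_i'/x_0'$. On the support,
$$\vartheta=-2\pi jm(2,1,1)+O(1),\qquad x_0,x_0'\asymp1,\qquad|x_0-x_0'|\gtrsim1.$$
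For a direction $v\in\mathbb R^4$, let $V_i=v_i-\frac12(x_i/x_0+x_i'/x_0')v_0$. The first and second derivatives along $v$ of the $i$th bracket in (13) are
$$2\vartheta_iV_i\qquad\text{and}\qquad\frac2{x_0}\big(V_i-\tfrac12\vartheta_iv_0\big)^2-\frac2{x_0'}\big(V_i+\tfrac12\vartheta_iv_0\big)^2.$$
Consider the Hessian of the sum in (13), in the six variables $(x,u_1,u_2)$. Its $(u,u)$ block vanishes. Its mixed block has as kernel the plane on which the three $\vartheta_iV_i$ have a common value $\mu$. Since $\sum u_i=0$, the $(x,x)$ block restricted to this plane is
$$2\Big(\frac1{x_0}-\frac1{x_0'}\Big)\Big(\mu^2\sum_iu_i\vartheta_i^{-2}+\tfrac14v_0^2\sum_iu_i\vartheta_i^2\Big).$$
The determinant is therefore
$$16(\vartheta_1\vartheta_2\vartheta_3)^2\Big(\frac1{x_0}-\frac1{x_0'}\Big)^2\Big(\sum_iu_i\vartheta_i^2\Big)\Big(\sum_iu_i\vartheta_i^{-2}\Big).$$
The last two factors equal
$$(2\pi jm)^2\big(3u_1+O(|u|/m)\big)\qquad\text{and}\qquad(2\pi jm)^{-2}\big(-\tfrac34u_1+O(|u|/m)\big).$$
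On the support $|u_1|\gg|u|\gg1$. So if $m$ is large, the Hessian determinant of $h\cdot F(x)$ in $(x,h)$ has modulus $\gtrsim1$. This is the reason for the choice of $P_0$.

6.3.4. *The dual sum.* Poisson summation in $x$ gives
$$\Sigma=\frac{H^2}{\operatorname{covol}\Lambda}\sum_{z\in T^{-1}\Lambda^*}I(z),\qquad I(z)=\iint a_1\,e\big(T(h\cdot F(x)-z\cdot x)\big)\,dx\,dh.$$
By 6.3.3, the map $\Gamma(x,h)=(\nabla_x(h\cdot F),F)$ has Jacobian $\gtrsim1$ in modulus. In particular $\partial F$ has both singular values $\gtrsim1$, so $|\nabla_x(h\cdot F)|\approx1$.

Split $a_1$ into $\lesssim1$ tame pieces with small support. We may then assume that $\Gamma$ has a tame inverse on a product of balls $\mathcal U\times\mathcal U'$ containing an $E^{-C}$-neighbourhood of $\Gamma(\operatorname{supp}a_1)$, and that $|z|\approx1$ on $\mathcal U$. The terms with $z\notin\mathcal U$ have negligible total. So do all terms if $0\notin\mathcal U'$.

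In the remaining case, put $(x(z),h(z))=\Gamma^{-1}(z,0)$. Stationary phase in six variables gives
$$I(z)=T^{-3}a_2(z)\,e(T\Psi(z))+\tilde O(T^{-4}),\qquad\Psi(z)=-z\cdot x(z),$$
with $a_2$ tame and supported in $\mathcal U$.

Let $N=TR^{-1/2}$. The ball $\mathcal U$ contains $\lesssim N^4$ points of $T^{-1}\Lambda^*$. This holds also for small $N$, because $0\notin\mathcal U$. Since $H^2R^2T^{-3}N^4=R^{8/3}(H/R)^3$, we obtain
$$\Sigma\lesssim R^{8/3}\Big(\frac HR\Big)^3\Big(N^{-4}\Big|\sum_za_2(z)e(T\Psi(z))\Big|+T^{-1}\Big).\tag{15}$$
If $H\le R^{1-1/500}$, the trivial bound already gives (14). Assume from now on that $H>R^{1-1/500}$, so that $N=R^{1/6}H/R$ is large.

6.3.5. *A fifth derivative.* We have $\nabla\Psi=-x(z)$. The map $z\mapsto(x(z),h(z))$ has four singular values $\gtrsim1$, while $h$ has only two components. Hence $\|\Psi''\|\gtrsim1$.

Scaling $h$ shows that $x(z)$ is locally homogeneous of degree $0$. So $\Psi''$ is homogeneous of degree $-1$, and
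$$\Psi^{(5)}[z,z,z,\cdot,\cdot]=-6\Psi''.$$
Thus $\|\Psi^{(5)}\|\gtrsim1$ at every point of $\mathcal U$.

Take a reduced basis of $T^{-1}\Lambda^*$. Its vectors have length $\approx1/N$, and its determinant is $\approx N^{-4}$. The coefficients of a quintic form are controlled by its values on $\{0,\dots,5\}^4$. So at any given point there is a lattice vector $v$ with $|v|\approx1/N$ and $|\partial_v^5\Psi|\approx N^{-5}$. After splitting $a_2$ into $\lesssim1$ further pieces, one vector $v$ works throughout a ball containing the support.

The lattice points in this ball form $\lesssim N^3$ progressions $z+nv$, each of length $\lesssim N$. Along each, $f(n)=T\Psi(z+nv)$ satisfies
$$|f^{(5)}|\approx TN^{-5}=R^{-1/6}(R/H)^4.$$
Van der Corput's test [14, Th. 5.13] states that if $\varpi\le|f^{(5)}|\le\kappa\varpi$ on an interval of length $\ell\ge1$, then
$$\sum_ne(f(n))\ll\kappa^{1/8}\ell\varpi^{1/30}+\ell^{7/8}\varpi^{-1/30}.$$
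After partial summation, the normalized sum in (15) is therefore
$$\lesssim R^{-1/180}(R/H)^{2/15}+R^{-11/720}(H/R)^{1/120}.$$
Since $H\lesssim R$, multiplication by $(H/R)^3$ leaves $\tilde O(R^{-1/180})$. This proves (14). ∎

## 7. The main theorem

**7.1. Main Theorem.** *Let $a$ be a weight. If $\eta$ is small enough in terms of the exponents in its tameness bounds, then*
$$\sum_{\substack{h\in L^*\\R^{2/5}\le|h|\le RE^2}}\Big|\sum_{P\ \mathrm{good}}S_P(h)\Big|^2\ll R^8E^{-6}.$$

*Proof.* It suffices to obtain the bound $R^8E^{-7}$ for each dyadic $H$, with $U_P$ in place of $S_P$. Write $\sum_PU_P=J^{-1}\sum_P\sum_{i=1}^JU_{P+iP_0}$. Cauchy's inequality gives
$$\sum_h\psi(h/H)\Big|\sum_PU_P(h)\Big|^2\le\frac{Q^3}J\sum_{|j|<J}|\mathcal C_j|\ll R^2\Big(\frac{\mathcal C_0}J+\max_{0<|j|<J}|\mathcal C_j|\Big).$$
We now choose the parameters in order.

In $\mathcal C_0$, the terms $K=K'$ contribute $\lesssim R^6$. So do the others, by (12) with $A=1$ and $t_0=20$. Thus $\mathcal C_0\ll E^{C_1}R^6$, and we take $J=\lceil E^{C_1+7}\rceil$.

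For $0<|j|<J$, the cells $P$ and $P+jP_0$ are disjoint. By (12) with $A=C_1+8$, the pairs with $|K-K'|\le t_0R$ contribute $\ll E^{C_2}R^6(t_0^{1/2}+R^{-1/2400})$ to $\mathcal C_j$. Here $C_2$ does not depend on $t_0$, and we take $t_0=E^{-2C_2-14}$.

By Proposition 6.2, the remaining pairs contribute $\ll E^{C_3}R^{6-1/180}$. None of the $C_i$ depends on $\eta$. For small $\eta$ we conclude that $\mathcal C_j\ll R^6E^{-7}$. ∎

7.2. *Proof of Theorem 1.4.*

7.2.1. Let $N_R(\xi)$ count the triples of distinct $m_i\in L$ with $R<|m_3-\xi|\le2R$ and
$$\big(|m_i-\xi|^2-|m_3-\xi|^2\big)_{i=1,2}\in\Omega.$$
Put $K=[m_i]$ and $p=\xi-m_3$. The displayed vector is $(|k_i|^2-2k_i\cdot p)_{i=1,2}$. When $\det K\ne0$ it equals $2K(c(K)-p)$.

Choose smooth functions with values in $[0,1]$ as follows.

- $\chi$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.
- $g_-\le1_\Omega\le g_+$, the $g_\pm$ are supported in $[-B-1,B+1]^2$, and $\int(g_+-g_-)\ll1/E$.
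- $\varrho_-$ is supported in $[1+1/E,2-1/E]$, while $\varrho_+$ equals $1$ on $[1-1/E,2+1/E]$. Both agree with $1_{[1,2]}$ at distance more than $2/E$ from the endpoints.

We may take the derivatives of order $n$ of $g_\pm$ and $\varrho_\pm$ to be $O(E^n)$. Put $a_\pm(K)=\chi(E|\det K|)\varrho_\pm(r(K))$ and
$$N^\pm(\xi)=\sum_{K\in L^2}a_\pm(K/R)\sum_{p\in\xi+L}g_\pm\big(2K(c(K)-p)\big).$$
For a counted triple with $|\det K|\ge R^2/E$, we have $|c(K)-p|\ll E/R$. Therefore
$$N^-\le N_R\le N^++N^{\rm thin},$$
where $N^{\rm thin}$ counts the triples with $|\det K|\le2R^2/E$. By Lemma 3.3, $\int N^{\rm thin}\ll R^2E^{-1/4}$.

7.2.2. The set of $\theta$ with $|\det K_\theta|\ll1/E$ has measure $O(E^{-1/3})$. By Poisson summation and (1),
$$\int_{\mathbb T}N^\pm=\Big(\int g_\pm\Big)\sum_K\frac{a_\pm(K/R)}{4|\det K|}=R^2\Big(|\Omega|\frac{(2\pi)^3}4\int_1^2r\,dr+O(E^{-1/3})\Big).$$
The main term is $3\pi^3|\Omega|R^2$.

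7.2.3. For $h\in L^*$, the substitution $p=c(K)-y/R$ gives
$$\int_{\mathbb T}N^\pm(\xi)e(h\cdot\xi)\,d\xi=R^{-2}\int_{|y|\ll E}e(-h\cdot y/R)\,S^{(y)}(h)\,dy.\tag{16}$$
Here $S^{(y)}$ is the sum of Lemma 3.4 for the weight $a_\pm(K)g_\pm(2Ky)$. These weights are tame with absolute exponents, uniformly in $y$ and $\Omega$. This fixes $\eta$ in Theorem 7.1.

Using the $\chi_P$, write $N^\pm=N^{\rm good}+N^{\rm bad}$. Formula (16) holds for each part. Let $\Pi$ be a smooth Fourier cutoff equal to $1$ for $|h|\le R^{2/5}$ and to $0$ for $|h|\ge2R^{2/5}$. It is uniformly bounded on $L^1(\mathbb T)$, and
$$N^\pm-\int N^\pm=\Pi\Big(N^\pm-\int N^\pm\Big)+(1-\Pi)N^{\rm bad}+(1-\Pi)N^{\rm good}.$$

By Lemma 3.4, the first term has $L^2$-norm $\lesssim R^{2-1/5}$.

Each triangle has mass $O(E/R^2)$. So by Lemma 3.6 the second term has $L^1$-norm $O(R^2E^{-3})$.

In the third term the frequencies $|h|>RE^2$ are negligible, since $\hat g_\pm(z)\ll_n(1+|z|/E)^{-n}$ for every $n$. By (16), Minkowski's inequality and Theorem 7.1, its $L^2$-norm is $\ll R^{-2}E^2\cdot R^4E^{-3}=R^2/E$.

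7.2.4. Altogether,
$$\int_{\mathbb T}\big|N_R-3\pi^3|\Omega|R^2\big|\,d\xi\ll R^{2-\eta/4}.$$
Sum this over $R=2^{-n}\sqrt\lambda$, $n\ge1$. Bounded radii contribute $O(1)$. We find that the number of triples with $|m_3-\xi|^2\le\lambda$ is $\pi^3|\Omega|\lambda$, up to $O(\lambda^{1-\eta/8})$ in $L^1$. The quantity $\pi\lambda R_3[\Omega](\lambda)$ lies between these counts at $\lambda-B$ and at $\lambda$. This proves the theorem with $\delta=\eta/8$. ∎

7.3. *Proof of Theorem 1.5.* Fix an integer $B$. Let $\varepsilon=\delta/10$ and $X=2^n$. Consider the $O(X^{5\varepsilon})$ pairs $(\lambda,\Omega)$ in which $\lambda\in[X/2,3X]$ is a multiple of $X^{1-\varepsilon}$, and $\Omega\subset[-B-1,B+1]^2$ has corners in $X^{-\varepsilon}\mathbb Z^2$. Let $\mathcal E_n$ be the set of $\xi$ for which some such pair has $\big|R_3[\Omega](\lambda)-\pi^2|\Omega|\big|>X^{-\varepsilon}$. By Theorem 1.4, $|\mathcal E_n|\ll X^{6\varepsilon-\delta}=X^{-4\varepsilon}$.

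Tile $\mathbb T$ by congruent parallelograms with sides $\asymp X^{-1/2-\varepsilon}$. Moving $\xi$ within a tile changes every value $|m-\xi|^2\ll X$ by $O(X^{-\varepsilon})$. The number of triples is monotone in $\lambda$ and $\Omega$. So if a tile contains a point outside $\mathcal E_n$, then
$$R_3[\Omega](\lambda)=\pi^2|\Omega|+O(X^{-\varepsilon})$$
throughout the tile, for all $\lambda\in[X,2X]$ and all rectangles $\Omega\subset[-B,B]^2$.

There are only $O(X^{1-2\varepsilon})$ other tiles. The points that lie in such tiles for infinitely many $n$ form a set of Hausdorff dimension at most $(1-2\varepsilon)/(\frac12+\varepsilon)\le2-\varepsilon$. Take the union over $B$, and put $\delta'=\varepsilon$. ∎

7.4. *Proof of Corollary 1.6.* For almost every $\xi$ the $\lambda_j$ are distinct, and both 1.2 and Theorem 1.5 apply. Let $N_j$ be the number of $k$ with $0<\lambda_k-\lambda_j\le s/\pi$. The averages of $N_j$ and of $N_j(N_j-1)$ tend to $s$ and $s^2$. It remains to average the inequalities
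$$N_j-\tfrac12N_j(N_j-1)\le1_{\{N_j\ge1\}}\le N_j.\qquad∎$$
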